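\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\Sp{\mathbb{S}}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Efimov's Theorem with Sharp Curvature Decay\\ and in Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a positive non increasing function and let $\rho$ denote the intrinsic distance to a point. We prove that if $\int^\infty t\,k(t)\,dt=\infty$, then a complete ${\cal C}^2$-surface in $\R^3$ with Gauss curvature $K\leq -k(\rho)$ outside a compact set has finite total curvature, is properly immersed and has ends asymptotic to half-lines. The result fails for every $k$ for which the integral converges. We also prove Efimov's theorem in $\HH^3$ and $\Sp^3$, together with its version for ends, with no assumption on the gradient of $K$ or on the principal curvatures.
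\end{abstract}

\section{Introduction}

By Hilbert's theorem \cite{Hi}, $\R^3$ contains no complete surface of constant negative curvature. Efimov \cite{E1} reached the same conclusion for ${\cal C}^2$-surfaces with $K\leq \text{const}<0$; see \cite{KM} for an exposition and \cite{Al} for a survey. Later \cite{E2} he allowed the negative function $K$ to approach zero, provided that
\begin{equation}\label{linear}
\bigl|\,|K(p)|^{-1/2}-|K(q)|^{-1/2}\bigr|\leq c_1\,d(p,q)+c_2
\end{equation}
for all points $p,q$. G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT} showed that if $K<0$ and \eqref{linear} hold outside a compact set, then the total curvature is finite. When $K\leq\text{const}<0$ outside a compact set, they also proved that the immersion is proper and that its ends are asymptotic to half-lines. In this last case the finiteness of the total curvature was obtained by Mendon\c{c}a \cite{Me} as well.

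Let $\rho$ be the intrinsic distance to a fixed point. Condition \eqref{linear} forces $K\leq -c/(1+\rho)^2$ for some $c>0$, and it also limits the oscillation of $K$. We show that the oscillation plays no role, and we find the exact rate of decay that can be allowed. In the whole paper, \emph{$k$ is a positive non increasing function on $[0,\infty)$}. Theorems \ref{total}, \ref{ends} and \ref{sharp} give:
\begin{quote}
{\sl If $\int^\infty t\,k(t)\,dt=\infty$, a complete ${\cal C}^2$-surface in $\R^3$ with $K\leq-k(\rho)$ outside a compact set has finite total curvature, is proper and has ends asymptotic to half-lines. If it has no boundary, the inequality cannot hold everywhere.

If $\int^\infty t\,k(t)\,dt<\infty$, there is a complete immersed plane with $K\leq-k(\rho)$ everywhere and infinite total curvature.}
\end{quote}
For instance, the bound $K\leq -c/(\rho^2\log\rho)$ at infinity is enough. The threshold agrees with the existence theory. Extending a theorem of Hong \cite{Ho}, Cao, Han, Huang and Wang \cite{CHHW} immerse in $\R^3$ the complete negatively curved planes on which $|K|$ is comparable to a function $K_*(\rho)$ with $\int^\infty tK_*(t)\,dt<\infty$, under additional conditions on $K_*$ and on the derivatives of $K$.

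Less was known in the hyperbolic space $\HH^3$ and in the sphere $\Sp^3$. Schlenker \cite{S1,S2} excluded complete surfaces with $K\leq\text{const}<-1$ in $\HH^3$, and with $K\leq\text{const}<0$ in $\Sp^3$, when $|\nabla K|\,|K|^{-3/2}$ is bounded. The results of \cite{GMT} in these spaces assume instead that a principal curvature stays away from zero, and the unconditional statement is recorded there as an open problem. We settle it in Corollary \ref{forms}:
\begin{quote}
{\sl There is no complete ${\cal C}^2$-surface without boundary with $K\leq\text{\rm const}<-1$ in $\HH^3$, or with $K\leq\text{\rm const}<0$ in $\Sp^3$.}
\end{quote}
This follows from two results about ends, Theorems \ref{hyp} and \ref{sph}:
\begin{quote}
{\sl A complete surface in $\HH^3$ with $K\leq-1-k(\rho)$ outside a compact set, where $\int^\infty k(t)\,dt=\infty$, has finite total curvature. So does every complete smooth surface in $\Sp^3$ with $K\leq0$ outside a compact set.}
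\end{quote}

Everything is deduced from one theorem on Codazzi pairs, proved in Section \ref{codazzi}. The general plan, which is to show that the third fundamental form is convex, is Efimov's, and Schlenker followed it in space forms. The curves used in Lemma \ref{box} are a smooth substitute for Efimov's chains. However, we do not use Efimov's main lemma, which relies on the Euclidean Gauss map. Its place is taken by an intrinsic inequality for discs of non positive curvature, Lemma \ref{sector}.

\section{Codazzi pairs with negative extrinsic curvature}\label{codazzi}

Surfaces are connected. We write $S$ for a surface with compact, possibly empty, boundary and $\Sigma$ for a surface without boundary. In this section all metrics and tensors are ${\cal C}^\infty$.

\begin{defi}
Let $I$ be a Riemannian metric with Levi-Civita connection $\nabla$, Gauss curvature $K$ and area element $dA$, and let $II=I(B\,\cdot,\cdot)$ be a symmetric form. Then $(I,II)$ is a {\sl Codazzi pair} if $(\nabla_XB)Y=(\nabla_YB)X$ for all $X,Y$. Its {\sl extrinsic curvature} is $K_e=\det B$.
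\end{defi}

Where $K_e\neq0$, the third fundamental form $h=I(B\,\cdot,B\,\cdot)$ is a Riemannian metric. The connection $B^{-1}\nabla B$ preserves $h$, and it has no torsion by the Codazzi equation. Hence, as is well known (see \cite[Section 2]{S2}),
\begin{equation}\label{third}
B\nabla^h_XY=\nabla_X(BY),\qquad K_h=K/K_e,\qquad dA_h=|K_e|\,dA.
\end{equation}

Our aim in this section is the following result.

\begin{teo}\label{main}
Let $I$ be a complete metric on $S$, and let $(I,II)$ be a Codazzi pair defined outside a compact set and satisfying there
\begin{equation}\label{H1}
K_e\leq-k(\rho),\qquad 0\leq K/K_e\leq b(\rho),
\end{equation}
where $b$ is positive and non decreasing. Suppose that, for some increasing sequence $t_n\to\infty$,
\begin{equation}\label{H2}
\sum_n\min\Bigl\{(t_n-t_{n-1})^2\,k(t_n),\ \frac1{b(t_n)}\Bigr\}=\infty.
\end{equation}
Then $\int_S|K|\,dA<\infty$, and $S$ is parabolic and has finite topology. If $S$ is a plane and the hypotheses hold on all of $S$, then $\int_S|K|\,dA\leq2\pi$.
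\end{teo}

\subsection{The local lemmas}

The first lemma involves only the metric $I$. It is an equality for a flat circular sector of angle at most $\pi/2$, except that the angle is replaced by its sine.

\begin{lem}\label{sector}
Let $(U,I)$ be a surface without boundary with $K\leq0$, and let $T_1,T_2$ be unit vector fields on $U$. Let $\Omega\subset U$ be a closed disc whose boundary is piecewise smooth, has no cusps, and consists of two arcs $C_1,C_2$ starting at a point $p$ and an arc $C_3$ joining their other ends. Put
\[
\mu=\sum_{i=1}^2\int_{C_i}|I(C_i',T_i)|,\qquad
\omega=\sum_{i=1}^2\int_{C_i}|\nabla_{C_i'}T_i|,\qquad
{\cal K}=\int_\Omega|K|\,dA .
\]
If $\alpha=|\sin\angle(T_1(p),T_2(p))|$ and $\Delta$ is the distance in $U$ from $p$ to $C_3$, then
\begin{equation}\label{sec}
\tfrac12(\alpha-2\omega-3{\cal K})\,\Delta^2\leq\mu\Delta+\text{\rm Area}(\Omega).
\end{equation}
\end{lem}

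\begin{proof}
All the terms of \eqref{sec} converge when $\partial\Omega$ is approximated by inscribed geodesic polygons. So we assume that $\Omega$ is a geodesic polygon, with $p$ and the ends of $C_3$ among its vertices. With its length metric, $\Omega$ is simply connected and locally CAT(0), since near a reentrant vertex it consists of two convex sectors glued along a geodesic. Thus it is CAT(0), see \cite[II.4.1 and II.11.1]{BH}. In particular, locally shortest paths are shortest, and the shortest path $\gamma_q$ in $\Omega$ from $p$ to $q$ is unique and depends continuously on $q$. It is a broken geodesic of $U$, which can only break at vertices of $\Omega$.

\medskip\noindent{\sc Step I: decomposition of $\Omega$.}
We use what is known for plane polygons as the shortest path map \cite{GH}. If $q\in\partial\Omega$ is not a vertex, let $z(q)$ be the last vertex on $\gamma_q$. We claim that $z(q)$ is locally constant outside a finite set.

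If the segment of $\gamma_q$ from $z(q)$ to $q$ runs along a side, then $z$ is constant on that open side. Otherwise the segment is interior to $\Omega$ except for its ends, and it is transversal to $\partial\Omega$ at $q$. In that case, suppose that $q_n\to q$ and $z(q_n)=z'\neq z(q)$. By continuity, $\gamma_q$ is unbroken after $z'$. So $q$ is the first point of $\partial\Omega$ on the geodesic prolongation of $\gamma_{z(q)}$. Each vertex gives at most one such point, and the claim follows.

Let $q(s)$ parametrize $\partial\Omega$ and let $\ell(s)$ be the length of $\gamma_{q(s)}$. We have divided $\partial\Omega$ into finitely many arcs, on each of which $\gamma_{q(s)}$ is a fixed path $\gamma_z$, of length $\ell_z$, followed by a geodesic from $z$. Let $R(s)$ be the length of this geodesic and $e(\theta(s))=(\cos\theta(s),\sin\theta(s))$ its initial direction. There are no conjugate points, so $R$ and $\theta$ are smooth. Write $I=d\varrho^2+J^2d\theta^2$ in polar coordinates at $z$. Since $J_{\varrho\varrho}=|K|J$, we have $\varrho\leq J\leq\varrho J_\varrho$.

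The final segments with $\theta'(s)\neq0$ have pairwise disjoint interiors. Indeed, by uniqueness of shortest paths, a common interior point would force the same vertex and the same direction, and so the same end. Integrating over these segments, and writing $m(s)=(J_\varrho-1)|\theta'|$ with $J_\varrho$ evaluated at $q(s)$, we get
\begin{equation}\label{swept}
\int_{\partial\Omega}m\,ds\leq{\cal K},\qquad
\int_{\partial\Omega}\tfrac12R^2|\theta'|\,ds\leq\text{Area}(\Omega).
\end{equation}

\medskip\noindent{\sc Step II: development.}
Let $\bar\gamma_s:[0,\ell(s)]\to T_pU$ be the development of $\gamma_{q(s)}$, that is, the polygonal line from the origin whose velocity is the parallel transport to $p$ of the unit velocity of $\gamma_{q(s)}$. For $q(s)\in C_i$, $i=1,2$, let $\bar T_i(s)\in T_pU$ be the parallel transport of $T_i(q(s))$ along $\gamma_{q(s)}$. Extend $\bar T_1$ as a constant along $C_3$. These objects depend continuously on $s$.

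On one of the arcs of Step I, identify $T_zU$ with $T_pU$ along $\gamma_z$. Then only the last edge $R\,e(\theta)$ of $\bar\gamma_s$ moves. If $T_i$ makes the angle $\varphi(s)$ with $\partial_\varrho$ at $q(s)\in C_i$, then $\bar T_i=e(\theta+\varphi)$ and
\begin{align*}
|\nabla_{q'}T_i|&=|\varphi'+J_\varrho\theta'|,& I(q',T_i)&=R'\cos\varphi+J\theta'\sin\varphi,\\
|\bar T_i'|&=|\varphi'+\theta'|,& \langle(R\,e(\theta))',\bar T_i\rangle&=R'\cos\varphi+R\theta'\sin\varphi.
\end{align*}
As $0\leq J-R\leq R(J_\varrho-1)$, along $C_i$ we have
\begin{equation}\label{dev}
|\bar T_i'|\leq|\nabla_{q'}T_i|+m,\qquad
|\langle(R\,e(\theta))',\bar T_i\rangle|\leq|I(q',T_i)|+Rm.
\end{equation}

\medskip\noindent{\sc Step III: the estimate.}
Fix $t\in(0,\Delta)$ such that $\{s:\ell(s)=t\}$ has measure zero. This excludes only countably many values. Define
\[
D_i(s)=\int_0^{\min\{t,\ell(s)\}}\bigl|\langle\dot{\bar\gamma}_s(\tau),\bar T_i(s)\rangle\bigr|\,d\tau,
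\]
on $C_1\cup C_3$ for $i=1$ and on $C_2$ for $i=2$. Thus $D_i$ is the sum of $|\langle a,\bar T_i\rangle|$ over the edges $a$ of $\bar\gamma_s$ truncated at length $t$. It is continuous and piecewise Lipschitz, and it vanishes at $p$. Almost everywhere,
\[
|D_i'|\leq t\,|\bar T_i'|+
\begin{cases}
|\langle(R\,e(\theta))',\bar T_i\rangle|&\text{if }\ell(s)<t,\\
(t-\ell_z)_+\,|\theta'|&\text{if }\ell(s)>t.
\end{cases}
\]
Only the second case occurs on $C_3$. Hence, by \eqref{swept} and \eqref{dev}, at the common end of $C_2$ and $C_3$ we have
\[
D_1+D_2\leq\mu+t(\omega+2{\cal K})+W(t),\qquad
W(t)=\int_{\{\ell>t\}}(t-\ell_z)_+\,|\theta'|\,ds.
\]
On the way from $p$ to that point, $\bar T_1$ and $\bar T_2$ turn by at most $\omega+{\cal K}$ in total. Moreover, every unit vector $a$ satisfies
$|\langle a,\bar T_1\rangle|+|\langle a,\bar T_2\rangle|\geq|\sin\angle(\bar T_1,\bar T_2)|$.
So $D_1+D_2\geq t(\alpha-\omega-{\cal K})$ at the same point, and
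\[
t(\alpha-2\omega-3{\cal K})\leq\mu+W(t).
\]
By Fubini's theorem, $\int_0^\infty W\,dt=\int\frac12R^2|\theta'|\,ds\leq\text{Area}(\Omega)$. Integration over $t\in(0,\Delta)$ gives \eqref{sec}.
\end{proof}

We shall apply Lemma \ref{sector} inside thin rectangles of the metric $h$.

\begin{defi}
Consider a Codazzi pair with $K_e<0$ and a vector $\xi\neq0$ at a point $p$. Let $a(y)$ be the unit speed $h$-geodesic leaving $p$ in the direction of $\xi$, let $n(y)$ be its $h$-unit normal, and put $\Phi(x,y)=\exp^h_{a(y)}(x\,n(y))$. For $r>0$ and $0<\alpha\leq1/10$, the rectangle
\[
\Pi=[-r,r]\times[-6\alpha r,6\alpha r]
\]
is {\sl admissible at $(p,\xi)$} if $\Phi$ is defined on $\Pi$ and $0\leq K_h\leq10^{-4}r^{-2}$ on $\Phi(\Pi)$. We write $V=[-r,r]\times[-2\alpha r,2\alpha r]$, and we denote by $\Gamma$ the union of the top side and the two vertical sides of $V$.
\end{defi}

\begin{lem}\label{box}
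If $\Pi$ is admissible, then $\Phi$ is an immersion of $\Pi$, and the pair induced on $\Pi$ has the following properties.
\begin{itemize}
\item[(a)] Every $(x,y)\in\Pi$ is joined to the origin by an $h$-geodesic in $\Pi$ whose length $s$ and initial angle $\theta_0$ with $\partial_x$ satisfy $|x|\leq s\leq2r$ and $|s\sin\theta_0-y|\leq|y|/10$.
\item[(b)] If $K_e\leq-1/G^2$ on $\Pi$ for a constant $G>0$, then the $I$-distance from the origin to $\Gamma$ is at most $33\,Gr$.
\end{itemize}
\end{lem}

\begin{proof}
Put $b_0=10^{-4}r^{-2}$. We have $\Phi^*h=dx^2+E^2dy^2$, where $E_{xx}=-K_hE$, $E(0,y)=1$ and $E_x(0,y)=0$. So $1-b_0x^2/2\leq E\leq1$ and $|E_x/E|\leq2b_0|x|$. In particular $\Phi$ is an immersion. A unit speed $h$-geodesic, with $x'=\cos\theta$ and $Ey'=\sin\theta$, satisfies
\[
x''=\frac{E_x}{E}\sin^2\theta,\qquad(\sin\theta)'=-\frac{E_x}{E}\cos\theta\sin\theta.
\]
Hence $|x''|\leq2b_0|x|$ and $|(\sin\theta)'|\leq2b_0r|\sin\theta|$. If the geodesic starts on the axis $x=0$ with angle $\theta_0$, it follows that
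\begin{equation}\label{straight}
|x'-\cos\theta_0|\leq\frac{|\cos\theta_0|}{100},\qquad
|y'-\sin\theta_0|\leq\frac{|\sin\theta_0|}{100},
\end{equation}
as long as it stays in $\Pi$ and its length is at most $2r$.

Therefore the geodesics from the origin reach $\partial\Pi$ transversally before length $2r$. The exit point depends continuously on $\theta_0$, and it defines a map of degree one onto $\partial\Pi$. The same holds for every homothetic rectangle $\sigma\Pi$, $0<\sigma\leq1$. So these geodesics cover $\Pi$, and (a) follows from \eqref{straight}.

To prove (b), we construct two functions $Y_1,Y_2$ on $V$ whose level curves are $h$-geodesics. For $|y_0|\leq4\alpha r$, the curve $Y_i=y_0$ is the geodesic through $(0,y_0)$ with $\theta_0=0$ if $i=1$, and with $\theta_0=\arcsin\alpha$ if $i=2$. By \eqref{straight}, it is a graph over $[-r,r]$ with $|y-y_0|\leq\frac32\alpha r$. Let $j$ be the normal component of the Jacobi field obtained by varying $y_0$. The axis is a geodesic, so $j(0)=\cos\theta_0$ and $j'(0)=0$. Thus
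\[
0<j\leq1,\qquad|j'|\leq2b_0r.
\]
Each family therefore foliates a region containing $V$, and $Y_i$ is well defined and smooth. It vanishes at the origin, it is negative on the bottom side of $V$, and it is at most $4\alpha r$. Let $\tau_i,\nu_i$ be the $h$-unit tangent and upward normal of its level curves, and put $T_i=B\tau_i$, an $I$-unit field. For every vector $X$, using \eqref{third},
\begin{equation}\label{leaves}
h(\nu_i,X)=j\,dY_i(X),\qquad
|\nabla_XT_i|_I=|\nabla^h_X\tau_i|_h=|j'\,dY_i(X)|.
\end{equation}

Let $e_1,e_2$ be $I$-orthonormal eigenvectors of $B$, with eigenvalues $\lambda_1>0>\lambda_2$. Write $B\nu_i=\cos\varphi\,e_1+\sin\varphi\,e_2$, and reflect this field in the first principal direction:
\[
X_i=\cos\varphi\,e_1-\sin\varphi\,e_2.
\]
The fields $X_1,X_2$ are smooth. They are everywhere independent, because $\nu_1,\nu_2$ are so by \eqref{straight}. Since $T_i$ is $I$-orthogonal to $B\nu_i$, we have $|I(X_i,T_i)|=|\sin2\varphi|$. On the other hand,
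\[
j\,dY_i(X_i)=I(B\nu_i,BX_i)=\lambda_1\cos^2\varphi+|\lambda_2|\sin^2\varphi\geq\sqrt{|K_e|}\,|\sin2\varphi|.
\]
Consequently,
\begin{equation}\label{chain}
dY_i(X_i)>0,\qquad|I(X_i,T_i)|\leq G\,dY_i(X_i).
\end{equation}

The function $dY_i(X_i)$ has a positive minimum on $V$. So the trajectory of $X_i$ from the origin is a simple arc which reaches $\partial V$, and it does so on $\Gamma$. The two trajectories meet only at the origin. Otherwise an arc of the first and an arc of the second, which is transversal to $X_1$, would bound a disc in $V$ invariant under the forward flow of $X_1$ or of $-X_1$, and $Y_1$ would be unbounded on that disc.

By Sard's theorem there are numbers $\sigma<1$, arbitrarily close to $1$, such that both trajectories first meet $\partial(\sigma V)$ transversally, at points of $\sigma\Gamma$. Let $C_1,C_2$ be the trajectories up to these points, $C_3$ the arc of $\sigma\Gamma$ between them, and $\Omega$ the enclosed disc. We apply Lemma \ref{sector} in the interior of $V$, where $K=K_hK_e\leq0$. The angle between $T_1$ and $T_2$ at the origin has sine $\alpha$, and the $h$-area of $V$ is at most $8\alpha r^2$. From \eqref{third}, \eqref{leaves} and \eqref{chain},
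\[
\mu\leq8G\alpha r,\qquad\omega\leq16\,b_0r^2\alpha,\qquad
{\cal K}\leq8\,b_0r^2\alpha,\qquad\text{Area}(\Omega)\leq8G^2\alpha r^2.
\]
In particular $2\omega+3{\cal K}\leq\alpha/2$, and \eqref{sec} gives $\Delta^2\leq32\,Gr\Delta+32\,G^2r^2$. Hence $\Delta\leq33\,Gr$, and we let $\sigma\to1$.
\end{proof}

\subsection{Convexity of the third fundamental form}\label{global}

In this subsection $\Sigma$ is a non compact surface without boundary which satisfies the hypotheses of Theorem \ref{main}. We fix a Riemannian metric $h$ on all of $\Sigma$, and a non empty compact set $C$ outside of which $h$ is the third fundamental form and \eqref{H1} holds. Geodesics, balls, norms and the exponential map refer to $h$, which need not be complete. The function $\rho$ is still the $I$-distance to a point, so it is proper.

We begin with a maximum principle at infinity. This is the only place where \eqref{H2} is used.

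\begin{lem}\label{maxp}
Let $v:\Sigma\to\R$ be continuous, with $\limsup_{p\to\infty}v(p)\leq0$, and let $\kappa,\rho_0>0$. Suppose that at each point $p$ of ${\cal O}=\{v>0,\ \rho>\rho_0\}$ there is a vector $\xi_p$ with $1\leq|\xi_p|\leq2$ such that, for every $Z\in T_p\Sigma$,
\begin{equation}\label{barrier}
v(\exp_p\epsilon Z)\geq v(p)+\epsilon\,h(\xi_p,Z)+\frac\kappa2\,\epsilon^2|Z|^2+o(\epsilon^2)\qquad\text{as }\epsilon\to0.
\end{equation}
Then $v\leq0$ outside a compact set.
\end{lem}

\begin{proof}
We may assume $C\subset\{\rho\leq\rho_0\}$. Along a geodesic in ${\cal O}$ with arc length $s$, the continuous function $v-\kappa s^2/2$ has non negative lower second symmetric derivative, so it is convex. Therefore, for $p\in{\cal O}$, $|Z|=1$ and $s\geq0$,
\begin{equation}\label{growth}
v(\exp_psZ)\geq v(p)+s\,h(\xi_p,Z)+\frac\kappa2s^2
\end{equation}
as long as the geodesic stays in ${\cal O}$.

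Suppose that the conclusion fails. Then $M(t)=\max_{\{\rho\geq t\}}v$ exists, is positive and tends to $0$. It is strictly decreasing for $t>\rho_0$, because $v$ has no local maximum in ${\cal O}$. Put $T=t_n-t_{n-1}$ and $m=M(t_{n-1})-M(t_n)$. We shall prove that, for all large $n$,
\begin{equation}\label{drop}
m\geq10^{-7}\kappa\,\min\{T^2k(t_n),\,1/b(t_n)\}.
\end{equation}
The left sides have a finite sum, so this contradicts \eqref{H2}.

Let $\eta=4m/T^2$. On $\{\rho\geq t_{n-1}\}$, the function
\[
f=v-\eta\,(t_n-\rho)_+^2
\]
attains its maximum at a point $p\in{\cal O}$, and $f(p)\geq M(t_n)$. The number $\lambda=t_n-\rho(p)$ is positive, since otherwise $f$ would increase to first order in the direction $\xi_p$. Also $\eta\lambda^2=v(p)-f(p)\leq m$, so $\lambda\leq T/2$. For every $q\in\Sigma$,
\begin{align}
v(q)>v(p)-\eta\lambda^2\quad&\Longrightarrow\quad v(q)>0\ \text{ and }\ \rho(q)<t_n,\label{room}\\
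v(q)\geq v(p)+\eta\lambda^2/15\quad&\Longrightarrow\quad\rho(q)\leq\rho(p)-\lambda/31.\label{far}
\end{align}
Indeed, in \eqref{room} we have $v(q)>M(t_n)$. Implication \eqref{far} is clear if $\rho(q)<t_{n-1}$. Otherwise $f(q)\leq f(p)$ gives $(t_n-\rho(q))_+^2\geq\frac{16}{15}\lambda^2\geq(\frac{32}{31}\lambda)^2$.

Define $r>0$ and $\alpha$ by $\kappa r^2=\frac45\eta\lambda^2$ and $\alpha=\kappa r/12$, so that
\[
\alpha r=\eta\lambda^2/15,\qquad\kappa r^2/2=6\alpha r.
\]
Since $\kappa r^2\leq m\to0$, for large $n$ we have $\alpha\leq1/10$ and $\rho\geq\rho_0+1$ on the closed ball of radius $2r$ about $p$.

\medskip\noindent{\sc Case I: $b(t_n)r^2>10^{-4}$.} Then \eqref{drop} follows from $m\geq\kappa r^2$.

\medskip\noindent{\sc Case II: $b(t_n)r^2\leq10^{-4}$.} We first show that $\Pi$ is admissible at $(p,\xi_p)$. Consider the numbers $\sigma\in(0,1]$ such that $\Phi$ is defined on $\sigma\Pi$ and maps it into the open set ${\cal O}'={\cal O}\cap\{\rho<t_n\}$. They form a non empty interval, open in $(0,1]$. For each of them $\sigma\Pi$ is admissible, so Lemma \ref{box}(a) and \eqref{growth} give, on $\sigma\Pi$,
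\begin{equation}\label{onbox}
v(\Phi(x,y))\geq v(p)+\frac\kappa2x^2+
\begin{cases}0.9\,y&\text{if }y\geq0,\\ 2.2\,y&\text{if }y\leq0.\end{cases}
\end{equation}
Thus $\Phi(\sigma\Pi)$ lies in $\{v\geq v(p)-14\alpha r,\ \rho\geq\rho_0+1\}$. This set does not depend on $\sigma$. It is compact because $v(p)-14\alpha r>0$, and it is contained in ${\cal O}'$ by \eqref{room}. Geodesics which stay in a compact set can be prolonged, so our interval is also closed in $(0,1]$. Hence $\Pi$ is admissible, \eqref{onbox} holds on $\Pi$, and $K_e\leq-k(t_n)$ on $\Phi(\Pi)$.

By \eqref{onbox}, $v\circ\Phi\geq v(p)+\alpha r$ on the three sides of $\Gamma$. Comparing \eqref{far} with Lemma \ref{box}(b), we get
\[
\frac\lambda{31}\leq\frac{33\,r}{\sqrt{k(t_n)}},\qquad\text{and so}\qquad
k(t_n)\leq\frac{10^6\eta}{\kappa}=\frac{4\cdot10^6\,m}{\kappa T^2}.
\]
This proves \eqref{drop}.
\end{proof}

Now consider the $h$-distance to infinity,
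\[
u(q)=\liminf_{p\to\infty}d_h(q,p)\in(0,\infty].
\]
Closed balls about $q$ of radius less than $u(q)$ are compact, so their points are joined to $q$ by minimizing geodesics. If $h$ is not complete, then $u$ is finite and $1$-Lipschitz, and the sets $\{u\geq\delta\}$, $\delta>0$, are complete. Moreover, the open ball about $q$ of radius $u(q)$ is not relatively compact, since otherwise a slightly larger ball would be.

\begin{lem}\label{concave}
Suppose that $h$ is not complete, and let $2\delta_0=\min_Cu$. Then $u$ is concave along every geodesic contained in $\{u<\delta_0\}$.
\end{lem}

\begin{proof}
If not, there is a unit speed geodesic $c:[0,l]\to\{u<\delta_0\}$ such that $u\circ c$ is somewhere smaller than the affine function $\phi_0$ with the same boundary values. Choose $\kappa>0$ so small that $e^{\kappa\delta_0}\leq2$ and that $u\circ c-\phi_0+\frac\kappa2t(l-t)$ has a negative minimum $-a$. Then $\phi=\phi_0-\frac\kappa2t(l-t)-a$ satisfies $\phi''=\kappa$ and $\phi\leq u\circ c$, with equality at some $t_*$ and with strict inequality at $0$ and $l$. Define
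\[
w(p)=\max_{0\leq t\leq l}\bigl(\phi(t)-d_h(c(t),p)\bigr).
\]
This function is continuous and smaller than $\delta_0$. From $\phi\leq u\circ c$ and the compactness of $[0,l]$, we get $\limsup_{p\to\infty}w\leq0$. The set $\{w>0\}$ is not relatively compact, because it contains the open ball of radius $u(c(t_*))$ about $c(t_*)$.

Take $\rho_0$ such that $\{\rho\leq\rho_0\}$ contains $c$ and the compact sets $\{d_h(c(0),\cdot)\leq\phi(0)\}$ and $\{d_h(c(l),\cdot)\leq\phi(l)\}$. Let $w(p)>0$ and $\rho(p)>\rho_0$. The maximum which defines $w(p)$ is then attained at some $t\in(0,l)$, and
\[
0<\ell:=d_h(c(t),p)<u(c(t)).
\]
So there is a minimizing geodesic $\gamma$ from $c(t)$ to $p$. Along it $u<2\delta_0$, hence it avoids $C$ and $K_h\geq0$ on it.

In a parallel orthonormal frame along $\gamma$ with first vector $\gamma'$, write $c'(t)=(\cos\theta,\sin\theta)$ and $Z=(z_1,z_2)\in T_p\Sigma$. Given $\tau\in\R$, let $X$ be the field along $\gamma$ which interpolates linearly between $\tau c'(t)$ and $Z$. The curve $\exp_\gamma(\epsilon X)$ joins $c(t+\epsilon\tau)$ to $\exp_p\epsilon Z$. By the variation formulas and $K_h\geq0$, its length is at most
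\[
\ell+\epsilon(z_1-\tau\cos\theta)+\frac{\epsilon^2}{2\ell}(z_2-\tau\sin\theta)^2+o(\epsilon^2).
\]
It follows that
\begin{align*}
w(\exp_p\epsilon Z)\geq w(p)&+\epsilon\bigl(\tau(\phi'(t)+\cos\theta)-z_1\bigr)\\
&+\frac{\epsilon^2}2\Bigl(\kappa\tau^2-\frac{(z_2-\tau\sin\theta)^2}{\ell}\Bigr)+o(\epsilon^2).
\end{align*}
Taking $Z=0$ and $\tau=1$, we see that $\phi'(t)+\cos\theta=0$ and $\sin\theta\neq0$. For arbitrary $Z$, the choice $\tau=z_2/\sin\theta$ then gives
\[
w(\exp_p\epsilon Z)\geq w(p)-\epsilon z_1+\frac\kappa2\,\epsilon^2z_2^2+o(\epsilon^2).
\]
Thus $v=(e^{\kappa w}-1)/\kappa$ satisfies \eqref{barrier}, with $\xi_p=-e^{\kappa w(p)}\gamma'(\ell)$. By Lemma \ref{maxp}, $\{w>0\}$ is relatively compact, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use Huber's theorem \cite{Hu}: a complete, non compact, oriented surface without boundary whose curvature has integrable negative part is conformally a compact surface with finitely many punctures, and its total curvature is at most $2\pi\chi\leq2\pi$.

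We may assume that $S$ is not compact. We may also assume that it is oriented: in a covering $\rho$ does not decrease, so \eqref{H1} persists. Attach discs along $\partial S$ and extend $I$ over them. This changes $\rho$ by a bounded amount, which is compensated by a translation of $k$, $b$ and $t_n$. We are now in the setting of Subsection \ref{global}, and we claim that
\begin{equation}\label{CV}
\int_{Q}K_h\,dA_h\leq2\pi\qquad\text{for every compact connected set }Q\supset C.
\end{equation}

If $h$ is complete, this is Huber's theorem. Otherwise take $0<\delta<\min\{\delta_0,\min_{Q}u\}$, and let $D$ be the component of $\{u\geq\delta\}$ which contains $Q$. It is complete and, by Lemma \ref{concave}, it contains every geodesic segment with ends in $D$. So $D$ is a surface with locally convex, possibly non smooth, boundary \cite[Theorem 1.6]{CG}. Divide $\partial D$ into a locally finite family of short arcs, and remove from $D$ the region between each arc and its chord. What remains is bounded by broken geodesics with interior angles at most $\pi$. Rounding the corners, we obtain a closed connected domain $D'$, with $Q\subset D'\subset D$, whose boundary is smooth and has geodesic curvature $k_g\geq0$.

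In outward Fermi coordinates along $\partial D'$ we have $h=ds^2+F_0^2dt^2$, with $F_0=1+k_g(t)s+O(s^2)$. Fix a cutoff function $\zeta$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Given a small positive smooth function $\epsilon(t)$, attach $\partial D'\times[0,\infty)$ to $D'$ with the metric $ds^2+F^2dt^2$, where
\[
F=1+k_gs+\zeta\bigl(s/\epsilon(t)\bigr)\,(F_0-1-k_gs).
\]
We can assume $F\geq1/2$. The result is then a smooth complete surface without boundary. The function $F_{ss}$ vanishes for $s\geq\epsilon(t)$, and it is bounded locally in $t$, independently of $\epsilon$. So the total absolute curvature $\iint|F_{ss}|\,ds\,dt$ of the attached part can be made as small as we like. Since $K_h\geq0$ on $D'\setminus Q$, Huber's theorem gives \eqref{CV}.

Outside $C$ we have $K_h\,dA_h=|K|\,dA$. Hence $\int|K|\,dA<\infty$, and Huber's theorem applied to $I$ gives parabolicity and finite topology. If $S$ is a plane and the hypotheses hold everywhere, we take $h$ to be the third fundamental form on all of $S$. Then \eqref{CV} yields $\int_S|K|\,dA\leq2\pi$. \qed

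\section{A sharp form of Efimov's theorem}

The two fundamental forms of a smooth surface in a space form of curvature $c$ are a Codazzi pair, with $K=c+K_e$. For a ${\cal C}^2$-surface, this equation defines $K$. One-sided surfaces are replaced by their two-sided double coverings. In this section $c=0$, and the relevant condition is
\begin{equation}\label{div}
\int_0^\infty t\,k(t)\,dt=\infty.
\end{equation}

\begin{teo}\label{total}
Let $\psi:S\to\R^3$ be a complete ${\cal C}^2$-immersion with $K\leq-k(\rho)$ outside a compact set, where $k$ satisfies \eqref{div}. Then $\int_S|K|\,dA<\infty$, and $S$ is parabolic and has finite topology.
\end{teo}

\begin{teo}\label{ends}
Under the same hypotheses, $\psi$ is proper and each of its ends is asymptotic to a half-line.
\end{teo}

\begin{teo}\label{sharp}
If \eqref{div} holds, there is no complete ${\cal C}^2$-immersion $\psi:\Sigma\to\R^3$ with $K\leq-k(\rho)$ everywhere. If \eqref{div} fails, there is a smooth one, with infinite total curvature.
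\end{teo}

\begin{remark}
Taking $k(t)=\text{const}/(1+t)^2$, we see that Theorem \ref{total} contains Theorems 3 and 4 of \cite{GMT}. For constant $k$, Theorems \ref{total} and \ref{ends} give Theorem 5 of \cite{GMT}.
\end{remark}

\begin{remark}\label{smooth}
Let $\psi$ be a complete ${\cal C}^2$-immersion in a space form, with $K<0$ and $K_e\leq-k(\rho)$ outside a compact set. Smooth maps are dense in the strong ${\cal C}^2$-topology \cite[Chapter 2]{Hir}. So there is a smooth immersion $\tilde\psi$, at distance at most $1$ from $\psi$, for which the lengths of tangent vectors and, outside a compact set, the functions $K$ and $K_e$ change by factors between $1/2$ and $2$. It is complete, and $\tilde K_e\leq-\frac12k(2\tilde\rho)$ outside a compact set. Replacing $k(t)$ by $\frac12k(2t)$ preserves the divergence of $\int tk$ and of $\int k$. Finite total curvature and parabolicity pass from $\tilde\psi$ to $\psi$.
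\end{remark}

\subsection{Proof of Theorems \ref{total}, \ref{ends} and \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{total}]
By Remark \ref{smooth}, we may assume that $\psi$ is smooth. As $k$ is non increasing, \eqref{div} implies $\sum4^nk(2^n)=\infty$. So Theorem \ref{main} applies, with $b=1$ and $t_n=2^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
By Theorem \ref{total} there are finitely many ends. Represent one of them by a half-cylinder ${\cal E}$ with smooth boundary, on which $K\leq-k(\rho)$. We first show that ${\cal E}$ has arbitrarily short non contractible loops and that $\psi({\cal E})$ is unbounded. For these two facts we may assume that $\psi$ is smooth, by Remark \ref{smooth}.

Let ${\cal E}_t$ be the set of points at distance greater than $t$ from $\partial{\cal E}$. On a complete half-cylinder of finite total curvature, the following holds by the work of Hartman \cite{Ha} and Shiohama \cite{Sh}; see also \cite[Chapters 4 and 5]{SST}. For almost every large $t$, $\partial{\cal E}_t$ is a piecewise smooth simple closed curve homotopic to $\partial{\cal E}$. Its length $L(t)$ has a limit slope $\beta=\lim L(t)/t\geq0$, and
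\begin{equation}\label{fiala}
L(t'')-L(t')\leq\int_{t'}^{t''}\Bigl(\beta+\int_{{\cal E}_t}K\,dA\Bigr)dt,\qquad t'<t''.
\end{equation}
For some constant $a$ we have $\rho\leq t+a$ on $\partial{\cal E}_t$, so
\[
\int_t^\infty k(s+a)L(s)\,ds\leq\int_{{\cal E}_t}|K|\,dA<\infty.
\]
By \eqref{div}, this forces $\beta=0$. If $L\geq L_0>0$ for almost all $t\geq t'$, then \eqref{fiala} would give
\[
L(t')\geq L_0\int_{t'}^\infty\!\int_t^\infty k(s+a)\,ds\,dt=\infty.
\]
So there is a divergent sequence of disjoint, non contractible, simple loops $\Gamma_n$ whose lengths tend to zero.

By a theorem of Burago \cite{Bu}, which extends one of Verner \cite{V}, a complete smooth half-cylinder in $\R^3$ with $K\leq0$ and with arbitrarily short non contractible loops is unbounded. Hence $\psi({\cal E})$ is unbounded.

We return to the original immersion and finish with the convex hull argument of \cite{GMT}. We may assume that the lengths $l_n$ of $\Gamma_n$ decrease. Choose $x_n\in\psi(\Gamma_n)$. As $K<0$, no height function has an interior local maximum on ${\cal E}$. So, for $n<m$, the image of the annulus between $\Gamma_n$ and $\Gamma_m$ lies in the convex hull of $\psi(\Gamma_n\cup\Gamma_m)$, and hence within distance $l_n$ of the segment $[x_n,x_m]$. In particular $\{x_n\}$ is unbounded. Passing to a subsequence, $|x_n|\to\infty$ and $x_n/|x_n|\to e$.

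Letting $m\to\infty$, we find that the image of the part of ${\cal E}$ beyond $\Gamma_n$ lies within distance $l_n$ of the half-line $x_n+[0,\infty)e$. Since $\langle x_n,e\rangle\to\infty$ and $l_n\to0$, the function $\langle\psi,e\rangle$ tends to infinity along the end, and the projection of $\psi$ on $e^\perp$ converges. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that \eqref{div} holds and that $\psi$ exists. The inequality $K\leq-k(\rho)$ passes to the universal covering. After the approximation of Remark \ref{smooth}, in which no compact set has to be excluded now, we may assume that $\Sigma$ is a smooth complete plane of negative curvature. Its circles of radius $t$ have length at least $2\pi t$. So $\int_\Sigma|K|\,dA\geq2\pi\int_0^\infty t\,k(t)\,dt=\infty$, which contradicts Theorem \ref{total}.

Suppose now that \eqref{div} fails. By mollifying $k((|s|-1)_+)$, we obtain a smooth even function $g(s)\geq k(|s|)$ with $\Lambda=\int_0^\infty(1+s)g(s)\,ds<\infty$. Let $f$ solve
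\[
f''=gf,\qquad f(0)=\epsilon:=e^{-\Lambda},\qquad f'(0)=0.
\]
It is even, positive and convex. For $s\geq0$ we have $f\leq\epsilon+sf'$, and so $(\epsilon+f')'\leq(1+s)g\,(\epsilon+f')$. Thus $\epsilon+f'\leq1$, and $|f'|<1$ on $\R$. The map
\[
\psi(s,\theta)=\Bigl(f(s)\cos\theta,\ f(s)\sin\theta,\ \int_0^s\sqrt{1-f'^2}\Bigr),\qquad(s,\theta)\in\R^2,
\]
induces on the plane the complete metric $ds^2+f^2d\theta^2$. The distance to the origin satisfies $\rho\geq|s|$, so $K=-g(s)\leq-k(|s|)\leq-k(\rho)$. The total curvature is infinite, because the metric is invariant under translations of $\theta\in\R$.
\end{proof}

\section{Efimov's theorem in $\HH^3$ and $\Sp^3$}

We now apply Theorem \ref{main} in the space forms of curvature $-1$ and $1$.

\begin{teo}\label{hyp}
Let $\psi:S\to\HH^3$ be a complete ${\cal C}^2$-immersion with $K\leq-1-k(\rho)$ outside a compact set, where $\int_0^\infty k(t)\,dt=\infty$. Then $S$ has finite total curvature, finite area and finite topology. Moreover, $\psi$ is proper and each end is asymptotic to a geodesic ray.
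\end{teo}

\begin{proof}
For the first assertion we may assume that $\psi$ is smooth, by Remark \ref{smooth}. Outside a compact set, $K_e=K+1\leq-k(\rho)$ and $K/K_e=1+1/|K_e|$. So \eqref{H1} holds with $b=1+1/k$. For $t_n=n$, the terms of \eqref{H2} are at least $k(n)/(1+k(0))$, and the series diverges. Thus Theorem \ref{main} applies. The area is finite because $|K|\geq1$ outside a compact set.

As in the proof of Theorem \ref{ends}, each end has a divergent sequence of non contractible loops $\Gamma_n$ with lengths $l_n$ decreasing to $0$. In the projective model of $\HH^3$, the end is a Euclidean surface of negative curvature, so it has the convex hull property. It is unbounded in $\HH^3$: otherwise the two ambient metrics would be comparable along it, in contradiction with Burago's theorem.

Neighborhoods of geodesic segments are convex in $\HH^3$, so we can repeat the convex hull argument. For a subsequence, points $x_n\in\psi(\Gamma_n)$ converge to an ideal point $x_\infty$, and the part of the end beyond $\Gamma_n$ lies within distance $l_n$ of the ray from $x_n$ to $x_\infty$. These rays leave every compact set as $n\to\infty$, and any two of them are asymptotic. This gives the last assertion.
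\end{proof}

In the sphere, no negative upper bound for $K$ is needed.

\begin{teo}\label{sph}
Let $\psi:S\to\Sp^3$ be a complete smooth immersion with $K\leq0$ outside a compact set, or a complete ${\cal C}^2$-immersion with $K<0$ outside a compact set. Then $S$ has finite total curvature and finite topology, and it is parabolic.

If $\psi$ is smooth, $\partial S=\emptyset$ and $K\leq0$ everywhere, then either $K\equiv0$, or $S$ is a plane and $\int_S|K|\,dA\leq2\pi$.
\end{teo}

\begin{proof}
Where $K\leq0$, we have $K_e=K-1\leq-1$ and $0\leq K/K_e<1$. The first part follows from Remark \ref{smooth} and Theorem \ref{main}, with $k=b=1$ and $t_n=n$.

For the second part, the universal covering is a plane, and its total absolute curvature is at most $2\pi$ by Theorem \ref{main}. If $K\not\equiv0$, the group of deck transformations is therefore finite. A finite group of isometries of a complete plane with $K\leq0$ has a fixed point, so this group is trivial.
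\end{proof}

\begin{cor}\label{forms}
A complete surface without boundary cannot be ${\cal C}^2$-immersed
\begin{itemize}
\item in $\HH^3$ with $K\leq-1-k(\rho)$, if $\int_0^\infty k(t)\,dt=\infty$;
\item in $\Sp^3$ with $K\leq-k(\rho)$, if $\int_0^\infty t\,k(t)\,dt=\infty$.
\end{itemize}
In particular, this excludes $K\leq\text{\rm const}<-1$ in $\HH^3$ and $K\leq\text{\rm const}<0$ in $\Sp^3$.
\end{cor}

\begin{proof}
As in the proof of Theorem \ref{sharp}, the universal covering would satisfy the same inequality and would have infinite total curvature. This contradicts Theorem \ref{hyp} or Theorem \ref{sph}.
\end{proof}

\begin{remark}
Theorem \ref{sph} removes the hypothesis on the principal curvatures from the results of \cite{GMT} in $\Sp^3$. Their results in $\HH^3$ allow $K_e$ to vanish, and so they are not contained in Theorem \ref{hyp}. We do not know whether the decay rates in Corollary \ref{forms} are optimal.
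\end{remark}

\begin{thebibliography}{99}
\bibitem{Al} V. Alexandrov, Around Efimov's differential test for homeomorphism, arXiv:2006.15322.
\bibitem{BH} M. R. Bridson and A. Haefliger, {\it Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Bu} D. Yu. Burago, Unboundedness of horn with finite positive part of curvature in the Euclidean space, {\it Math. Notes} {\bf 36} (1984), 607--612.
\bibitem{CHHW} W. Cao, Q. Han, F. Huang and D. Wang, The isometric immersion of negatively curved surfaces with finite total curvature, arXiv:2308.02832.
\bibitem{CG} J. Cheeger and D. Gromoll, On the structure of complete manifolds of nonnegative curvature, {\it Ann. of Math.} {\bf 96} (1972), 413--443.
\bibitem{E1} N. V. Efimov, Generation of singularities on surfaces of negative curvature, {\it Mat. Sb.} {\bf 64(106)} (1964), 286--320.
\bibitem{E2} N. V. Efimov, Differential criteria for homeomorphism of certain mappings with applications to the theory of surfaces, {\it Mat. Sb.} {\bf 76(118)} (1968), 499--512.
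\bibitem{GMT} J. A. G\'alvez, A. Mart\'{\i}nez and J. L. Teruel, Complete surfaces with ends of non positive curvature, arXiv:1405.0851.
\bibitem{GH} L. Guibas, J. Hershberger, D. Leven, M. Sharir and R. E. Tarjan, Linear-time algorithms for visibility and shortest path problems inside triangulated simple polygons, {\it Algorithmica} {\bf 2} (1987), 209--233.
\bibitem{Ha} P. Hartman, Geodesic parallel coordinates in the large, {\it Amer. J. Math.} {\bf 86} (1964), 705--727.
\bibitem{Hi} D. Hilbert, \"Uber Fl\"achen von constanter Gaussscher Kr\"ummung, {\it Trans. Amer. Math. Soc.} {\bf 2} (1901), 87--99.
\bibitem{Hir} M. W. Hirsch, {\it Differential Topology}, Springer, 1976.
\bibitem{Ho} J. Hong, Realization in $\R^3$ of complete Riemannian manifolds with negative curvature, {\it Comm. Anal. Geom.} {\bf 1} (1993), 487--514.
\bibitem{Hu} A. Huber, On subharmonic functions and differential geometry in the large, {\it Comment. Math. Helv.} {\bf 32} (1957), 13--72.
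\bibitem{KM} T. Klotz Milnor, Efimov's theorem about complete immersed surfaces of negative curvature, {\it Adv. Math.} {\bf 8} (1972), 474--543.
\bibitem{Me} S. Mendon\c{c}a, Complete negatively curved immersed ends in $\R^3$, arXiv:1405.1280.
\bibitem{S1} J.-M. Schlenker, Surfaces \`a courbure extrins\`eque n\'egative dans l'espace hyperbolique, {\it Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 34} (2001), 79--130.
\bibitem{S2} J.-M. Schlenker, Complete surfaces with negative extrinsic curvature, arXiv:math/9912101.
\bibitem{Sh} K. Shiohama, Cut locus and parallel circles of a closed curve on a Riemannian plane admitting total curvature, {\it Comment. Math. Helv.} {\bf 60} (1985), 125--138.
\bibitem{SST} K. Shiohama, T. Shioya and M. Tanaka, {\it The Geometry of Total Curvature on Complete Open Surfaces}, Cambridge University Press, 2003.
\bibitem{V} A. L. Verner, Unboundedness of a hyperbolic horn in Euclidean space, {\it Siberian Math. J.} {\bf 11} (1970), 15--21.
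\end{thebibliography}
\end{document}
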